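# Bernstein–Sato Roots of Hyperplane Arrangements from a Likelihood Perspective

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all hyperplanes in the Bernstein–Sato variety of an arbitrary hyperplane arrangement in terms of one integer for each dense edge. For an essential indecomposable central arrangement of $d$ hyperplanes in $\mathbb C^n$, we prove that $-j/d$ is a root of the Bernstein–Sato polynomial for all $n\le j\le 2d-n$. This leaves at most $n-2$ candidates undecided. For tame arrangements, we compute the Bernstein–Sato ideal and all roots from the Hilbert function of the likelihood critical points.

**Contents.** 1. Introduction · 2. Polynomial classes in twisted cohomology · 3. Critical points and logarithmic forms · 4. Bernstein–Sato ideals and polynomials · 5. Examples

## 1. Introduction

### Slopes and their translates

Let $\mathcal A$ be a central arrangement in $V=\mathbb C^n$, given by a tuple $F=(\ell_1,\dots,\ell_d)$ of pairwise non-proportional linear forms. Let $\mathcal D$ be the Weyl algebra of $V$. For $0\neq a\in\mathbb N^d$, the *Bernstein–Sato ideal* is
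$$B_F^a=\{b\in\mathbb C[s_1,\dots,s_d]\mid b\,\ell^s\in\mathcal D[s]\,\ell^{s+a}\},\qquad \ell^s=\ell_1^{s_1}\cdots\ell_d^{s_d}.$$
For $f=\ell^m$ with $m\in\mathbb Z_{>0}^d$, the *Bernstein–Sato polynomial* $b_f(\sigma)$ is the monic polynomial of least degree with $b_f(\sigma)f^\sigma\in\mathcal D[\sigma]f^{\sigma+1}$. Affine arrangements reduce to central ones, since both invariants are determined locally.

Sattelberger and van der Veer [SV] relate the slopes of Bernstein–Sato hyperplanes to the escape of critical points in maximum likelihood estimation. They raise the problem of finding the affine translates. For indecomposable arrangements they find the first one, $s_1+\dots+s_d+n=0$. We find all of them.

For an edge $X$ of $\mathcal A$, let $r_X$ be its codimension and $d_X$ the number of hyperplanes containing it. For $v\in\mathbb C^d$, let $v_X$ be the sum of the corresponding entries. To each dense edge we attach two integers:

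- $\rho_X$ is the least degree in which polynomials span the twisted cohomology of the projective complement of $\mathcal A_X$, for very general exponents;
- $\rho_X^{\rm ML}$ is the least degree in which polynomials interpolate all functions on the likelihood critical points of $\mathcal A_X$, for general data.

**Theorem 4.1.** *For every arrangement, the codimension-one components of $V(B_F^a)$ are exactly the hyperplanes*
$$s_X+j=0,\qquad X\text{ dense},\quad a_X>0,\quad r_X\le j<r_X+a_X+\rho_X.$$

We show that $d_X-2r_X+1\le\rho_X\le\rho_X^{\rm ML}$ (Corollary 3.4). We also show that $\rho_X\le d_X-r_X-1$ if $r_X\ge2$ (Corollary 4.4).

### Roots of Bernstein–Sato polynomials

Components of $V(B_F^a)$ do not formally specialize to roots of $b_f$; see the discussion in [DY]. We prove that all of the hyperplanes above do.

**Theorem 4.2.** *Let $f=\ell^m$ and let $X$ be a dense edge. Then $-j/m_X$ is a root of $b_f$ for $r_X\le j<r_X+m_X+\rho_X$. In particular, it is a root for $r_X\le j\le m_X+d_X-r_X$.*

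For reduced $f$, Saito's bound on the roots [Sai] then gives
$$\bigcup_{X\text{ dense}}\Big\{-\tfrac{j}{d_X}\ \Big|\ r_X\le j\le 2d_X-r_X\Big\}\ \subseteq\ V(b_f)\ \subseteq\bigcup_{X\text{ dense}}\Big\{-\tfrac{j}{d_X}\ \Big|\ r_X\le j\le 2d_X-\min(r_X,2)\Big\}.\tag{1}$$
The left side is the set of roots in the free case [Mai, Bat20]. Thus the free formula is a lower bound for every arrangement. The right side is attained by generic arrangements [Wal05]. The two sides cannot be made to agree combinatorially, by Walther's example [Wal17].

The best previous result for arbitrary arrangements is the $n/d$ conjecture, proved by Davis and Yang [DY] and by Wu [Wu], together with the extension to $n\le j\le d-1$ in [DY]. These roots lie in $(-1,0)$. What is new in Theorem 4.2 is the range below $-1$. We also include a short independent proof for the known range. In rank three, all roots were found by Bath [Bat24]. Upper bounds for the hyperplanes of $V(B_F^a)$ with $a=(1,\dots,1)$ are in [Bat22].

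### Tame arrangements

An arrangement is *tame* if its module of logarithmic $p$-forms has projective dimension at most $p$ for all $p$. Free arrangements, generic arrangements and all arrangements of rank at most three are tame. For this class, the likelihood equations give the whole answer.

**Corollary 4.5.** *Let $\mathcal A$ be tame. Then $B_F^a$ is generated by*
$$\prod_{\substack{X\text{ dense}\\ a_X>0}}\ \prod_{j=r_X}^{r_X+a_X+\rho_X^{\rm ML}-1}(s_X+j).$$
*The roots of $b_{\ell^m}$ are exactly the numbers $-j/m_X$ with $X$ dense and $r_X\le j<r_X+m_X+\rho_X^{\rm ML}$.*

For free arrangements, these ideals were computed by Maisonobe [Mai] for $a=(1,\dots,1)$ and by Guo, Wu and Xiang [GWX] for all $a$.

Two observations drive the proofs. First, polynomials of low degree are orthogonal to each other under the intersection pairing, so they cannot span twisted cohomology. This is a form of the Euler–Jacobi theorem. It needs no freeness, in contrast to the duality of Narváez Macarro [NM] that inspired it. Second, failure to span is a closed condition on the exponents. It therefore persists at the possibly resonant exponents that govern $b_f$. Detecting roots through polynomial classes goes back to Walther [Wal05] and Saito [Sai].

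We do not determine multiplicities of roots. For non-tame arrangements, we do not decide whether $\rho_X=\rho_X^{\rm ML}$, and we do not describe components of higher codimension or the roots they might contribute.

### Notation and conventions

We write $S=\mathbb C[V]$, $g=\ell_1\cdots\ell_d$, $\mathbf 1=(1,\dots,1)$ and $|v|=\sum v_i$. An *edge* is an intersection of a non-empty set of hyperplanes of $\mathcal A$. The hyperplanes containing an edge $X$ induce an arrangement $\mathcal A_X$ in $V/X$. We call $X$ *dense* if $\mathcal A_X$ is indecomposable. A subscript $X$ on an invariant refers to $\mathcal A_X$. *Very general* means outside a countable union of hypersurfaces, and SNC stands for simple normal crossings.

## 2. Polynomial classes in twisted cohomology

This section defines $\rho$ and establishes its basic properties. In Sections 2 and 3, $\mathcal A$ is essential and indecomposable, and $n\ge2$. Put $N=n-1$ and $\mathbb P=\mathbb P(V)$. Let $\iota\colon U\hookrightarrow\mathbb P$ be the complement of $\mathcal A$. Indecomposability implies $d>n$ and $\beta:=(-1)^N\chi(U)>0$ [Cra].

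**Definition 2.1.** For $k\in\mathbb Z$, let $\Pi_k=\{s\in\mathbb C^d\mid |s|+n+k=0\}$. For $s\in\Pi_k$, put
$$H(s)=S[1/g]_k\,\ell^s\Big/\sum_i\partial_i\big(S[1/g]_{k+1}\,\ell^s\big).$$
Let $P(s)\subseteq H(s)$ be the image of $S_k\,\ell^s$.

For $c\in\mathbb N^d$, we have $H(s+c)=H(s)$ and $P(s+c)\subseteq P(s)$.

Let $E$ be the Euler field. The map $q\ell^s\mapsto i_E(q\ell^s\,dx)$ identifies the numerator of $H(s)$ with the twisted $N$-forms on $U$. The denominator corresponds to the exact forms. Indeed, $i_Ed\eta=-d\,i_E\eta$ for $\eta$ homogeneous of degree zero, and every twisted form $\zeta$ on $U$ equals $i_E(\operatorname{dlog}\ell_1\wedge\zeta)$. As $U$ is affine, $H(s)=H^N(U,L_s)$, where $L_s$ is the rank one local system of flat sections.

We call $s$ *non-resonant* if $s_X\notin\mathbb Z$ for all edges $X\ne0$. In that case $\iota_!L_s=R\iota_*L_s$. Hence $H_c^q(U,L_s)=H^q(U,L_s)$, these groups vanish for $q\ne N$, and $\dim H(s)=\beta$.

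Let $Y\to\mathbb P$ be the wonderful model obtained by blowing up all edges $X\ne0$ [DP]. Its boundary $D=\sum D_X$ is an SNC divisor. Let $\xi$ be a general linear form and $G\subset Y$ the preimage of $\{\xi=0\}$, so that $D+G$ is SNC. Put $W=\{u\in\mathbb C^d\mid |u|=0\}$ and $\omega_u=\sum u_i\operatorname{dlog}\ell_i$. We use two standard facts.

- **(W1)** The forms $\omega_u$, $u\in W$, generate $\Omega_Y^1(\log D)$ [Tev, Huh].
- **(W2)** The groups $H^q(Y,\Omega_Y^p(\log(D+G)))$ vanish for $q>0$. For $q=0$, they are spanned by products of logarithmic differentials of ratios of $\ell_1,\dots,\ell_d,\xi$ [ESV].

The next lemma is due to Deligne; see [EV, §2].

**Lemma 2.2.** *Let $R$ be a commutative $\mathbb C$-algebra, $\Delta$ an SNC divisor on $Y$, and $M$ a line bundle. Equip $M\otimes R$ with an $R$-linear integrable logarithmic connection, with residue $\nu\in R$ along a component $\Delta_0$. If $\nu-1$ is a unit, then*
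$$\Omega_Y^\bullet(\log\Delta)\otimes M\otimes R\hookrightarrow\Omega_Y^\bullet(\log\Delta)\otimes M(\Delta_0)\otimes R$$
*is a quasi-isomorphism. If $\nu-l$ is a unit for all integers $l\ge1$, then allowing arbitrary poles along $\Delta_0$ does not change the hypercohomology.*

*Proof.* Let $y$ be a local coordinate defining $\Delta_0$. On the quotient complex, contraction with $y\partial_y$ is a null-homotopy for multiplication by $\nu-1$. The second claim follows by iteration. ∎

**Proposition 2.3.** *For each $k$, there is an integer $0\le h(k)\le\beta$ such that*
$$\dim H(s)/P(s)\ge\beta-h(k)\qquad\text{for all }s\in\Pi_k,$$
*with equality for very general $s$.*

*Proof.* Let $B$ be the coordinate ring of $\Pi_k$. Applying Definition 2.1 over $B$ gives countably generated $B$-modules $\mathbf H_k$ and $\mathbf Q_k$. Their fibers are $H(s)$ and $H(s)/P(s)$, since tensor products are right exact.

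Let $R$ be the local ring of a point of $\Pi_k$. By Lemma 2.2, for $c\gg0$, the module $\mathbf H_k\otimes R$ is the $N$-th hypercohomology of a twisted complex with terms $\Omega_Y^p(\log D)(cD)\otimes R$. It is therefore finitely generated, and so is its quotient $\mathbf Q_k\otimes R$.

Let $\gamma$ be the generic rank of $\mathbf Q_k$. By Nakayama's lemma, every fiber has dimension at least $\gamma$. Choose a map $B^\gamma\to\mathbf Q_k$ with torsion cokernel. This cokernel is countably generated, so its very general fiber vanishes. Hence the very general fiber of $\mathbf Q_k$ has dimension $\gamma$, and $\gamma\le\beta$. Put $h(k)=\beta-\gamma$. ∎

Thus $h(k)=\dim P(s)$ for very general $s\in\Pi_k$. The function $h$ is non-decreasing and vanishes for $k<0$.

**Proposition 2.4.** *Let $s\in\Pi_k$ with $k>d-n$. Assume that $s_X+d_X\notin\mathbb Z_{>0}$ for all edges $X\ne0$. Then $P(s)=H(s)$.*

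*Proof.* Put $e=k+n-d\ge1$. The multivalued function $\Phi=\ell^{s+\mathbf 1}\xi^e$ has degree zero. The complex $\Phi\cdot\Omega_Y^\bullet(\log(D+G))$ has residue $s_X+d_X$ along $D_X$ and residue $e$ along $G$.

By Lemma 2.2, we may allow arbitrary poles along $D$ and lower the residue along $G$ to $1$. The result is a subcomplex of the twisted de Rham complex of $U$ with the same term in degree $N$. Since $U$ is affine, its $N$-th hypercohomology surjects onto $H(s)$.

By (W2), $H(s)$ is therefore spanned by the classes of the elements $\Phi/w$, where $w$ is a product of $n$ distinct members of $\{\ell_1,\dots,\ell_d,\xi\}$. Each of these is $\ell^s$ times the polynomial $g\xi^e/w$. ∎

In particular, $h(k)=\beta$ for $k>d-n$.

**Definition 2.5.** We put $\rho=\min\{k\mid h(k)=\beta\}$.

**Lemma 2.6.** *If $k\ge1$ and $h(k)=h(k-1)$, then $h(k)=\beta$.*

*Proof.* Let $s\in\Pi_{k+1}$ be very general, and let $e_i$ be the unit vectors. Comparing dimensions gives $P(s+e_i)=P(s+e_i+e_1)$ for all $i$. The $\ell_i$ span $S_1$, so
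$$P(s)=\sum_iP(s+e_i)=\sum_iP(s+e_1+e_i)=P(s+e_1).$$
Hence $h(k+1)=h(k)$. By induction, $h$ is constant from $k$ on, and its value is $\beta$. ∎

For $n=1$, Definition 2.1 gives $\beta=1$ and $h(k)=1$ for $k\ge0$. In that case we put $\rho=\rho^{\rm ML}=0$.

## 3. Critical points and logarithmic forms

We now bound $\rho$ from above by means of the likelihood equations, and from below by means of the intersection pairing.

For a general data vector $u\in W$, the form $\omega_u$ has exactly $\beta$ zeros on $U$, all non-degenerate [OT, Huh]. They form the set $Z_u\subset\mathbb P$ of critical points of the likelihood function $\ell^u$.

**Definition 3.1.** Let $h^{\rm ML}$ be the Hilbert function of $Z_u$ for general $u$. We put $\rho^{\rm ML}=\min\{k\mid h^{\rm ML}(k)=\beta\}$.

Let $\Omega^p(\log\mathcal A)$ be the sheaf on $\mathbb P$ of meromorphic $p$-forms $\eta$ such that $\eta$ and $d\eta$ have at most simple poles along $\mathcal A$. These sheaves are closed under $d$, under wedge products, and under contraction with logarithmic vector fields [KSa]. For $s\in\Pi_k$, put
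$$K^p=\Omega^p(\log\mathcal A)(k+n-d),\qquad \nabla_s=d+\sum_i(s_i+1)\operatorname{dlog}\ell_i\wedge{}.$$
Write $K_s=(K^\bullet,\nabla_s)$. Multiplication by $\ell^{s+\mathbf 1}$ maps $K_s$ into the twisted de Rham complex of $U$. We have $K^N=\mathcal O(k)$, and the induced map $S_k=H^0(K^N)\to H(s)$ has image $P(s)$. By GAGA, the hypercohomology of $K_s$ can be computed analytically.

The following argument with local Euler fields is familiar from logarithmic comparison theorems and from the study of critical sets; compare [Bat22, CDFV].

**Lemma 3.2.**

1. *If $s$ is non-resonant, then $\iota_!L_s\to K_s^{\rm an}$ is a quasi-isomorphism. The hypercohomology of $K_s$ is $H(s)$, in degree $N$.*
2. *If $u\in W$ is general, the hypercohomology of $(K^\bullet,\omega_u\wedge)$ is $H^0(Z_u,\mathcal O(k))$, in degree $N$.*

*Proof.* Let $x\in\mathbb P\setminus U$, and let $X$ be the smallest edge containing $x$. Let $\theta$ be the Euler field of an affine chart centered at $x$. It is logarithmic near $x$.

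(1) After absorbing a holomorphic unit, the stalk at $x$ becomes the complex of logarithmic forms multiplied by $\prod_{\ell_i(x)=0}\ell_i^{s_i+1}$. Homogeneous components of logarithmic forms are logarithmic. The Lie derivative along $\theta$ acts on the component of weight $w\in\mathbb Z$ by $s_X+d_X+w$. The reciprocals of these numbers exist and are bounded, so the Lie derivative is invertible on convergent series. By Cartan's formula, the stalk is acyclic. On $U$, the Poincaré lemma applies.

(2) The function $i_\theta\omega_u$ takes the value $u_X\ne0$ at $x$. Hence $i_\theta$, divided by this unit, contracts the complex near $x$. On $U$, we have the Koszul complex of a section with non-degenerate zeros, which resolves $K^N|_{Z_u}$. ∎

**Theorem 3.3.** *For all $k\in\mathbb Z$, the following hold.*

1. *$h(k)\ge h^{\rm ML}(k)$.*
2. *If $\mathcal A$ is tame, then $h(k)=h^{\rm ML}(k)$.*
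3. *$h(k)+h(d-2n-k)\le\beta$.*

*Proof.* (1) We degenerate twisted cohomology to the likelihood equations, in the spirit of [MT]. Fix $s\in\Pi_k$ and a general $u\in W$. Equip $K^\bullet\otimes\mathbb C[t]$ with the differential $t\nabla_s+\omega_u\wedge{}$. Its Čech complex is a bounded complex of free $\mathbb C[t]$-modules with finitely generated cohomology.

At $t=0$, the cohomology is concentrated in degree $N$, by Lemma 3.2(2). Near $t=0$ it is therefore a vector bundle compatible with base change. The map from $S_k$ has rank $h^{\rm ML}(k)$ at $t=0$, hence at least this rank for general $t$.

For $t\ne0$, rescaling the terms identifies the fiber with $K_{s+u/t}$. The point $s+u/t$ is non-resonant for all but countably many $t$. For such a general $t$, Lemma 3.2(1) gives
$$\dim H(s+u/t)/P(s+u/t)\le\beta-h^{\rm ML}(k).$$
Proposition 2.3 gives the claim.

(2) The sheaf $\Omega^p(\log\mathcal A)$ is associated to the kernel of $i_E$ on the module of logarithmic $p$-forms on $V$. This kernel is a direct summand, so tameness gives it depth at least $n-p$. Hence
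$$H^q(\mathbb P,K^p)=0\qquad\text{for }q>0,\ p+q<N.$$
Consider the spectral sequence $E_1^{p,q}=H^q(K^p)$ of either complex in Lemma 3.2. No differential $d_r$ with $r\ge2$ hits the row $q=0$, and the abutment is concentrated in degree $N$. So this row is exact in degrees $p<N$, and its last cokernel is the image of $S_k$. In both cases, that image has dimension
$$\sum_p(-1)^{N-p}\dim H^0(\mathbb P,K^p).$$

(3) Let $s\in\Pi_k$ be very general and put $s'=-s-\mathbf 1$. Then $s'$ is a very general point of $\Pi_{d-2n-k}$, and $L_{s'}$ is dual to $L_s$. We have $\ell^{s+\mathbf 1}\ell^{s'+\mathbf 1}=g$. The product of two logarithmic forms is logarithmic, and multiplying it by $g$ makes it regular. So the wedge product is a morphism of complexes
$$K_s\otimes K_{s'}\longrightarrow\Omega_{\mathbb P}^\bullet.$$
By Lemma 3.2(1), it extends $\iota_!L_s\otimes\iota_!L_{s'}\to\mathbb C_{\mathbb P}$. The induced pairing $H(s)\times H(s')\to H^{2N}(\mathbb P,\mathbb C)$ is thus the Poincaré pairing. It is perfect, because $H_c^N(U,L_s)=H^N(U,L_s)$.

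The spaces $P(s)$ and $P(s')$ come from the subcomplexes concentrated in degree $N$. The product of two $N$-forms is zero, since $N\ge1$. Hence $P(s)$ and $P(s')$ are orthogonal, and their dimensions add up to at most $\beta$. ∎

**Corollary 3.4.** *We have $\max(0,\,d-2n+1)\le\rho\le\rho^{\rm ML}$, and $\rho=\rho^{\rm ML}$ if $\mathcal A$ is tame. Moreover, $h(k)>h(k-1)$ if and only if $0\le k\le\rho$.*

*Proof.* Theorem 3.3(1) gives $\rho\le\rho^{\rm ML}$ and $h(0)=1$. Part (3) then gives $h(d-2n)<\beta$. The tame case is part (2). The last claim follows from Lemma 2.6. ∎

The corollary also holds for $n=1$.

## 4. Bernstein–Sato ideals and polynomials

In this section, $\mathcal A$ is an arbitrary central arrangement. We translate the preceding results into statements about $B_F^a$ and $b_f$.

### 4.1. The Bernstein–Sato hyperplanes

We use Kashiwara's equivalence [HTT, Theorem 1.6.1] with coefficients, as in [GWX]. Let $R$ be a commutative $\mathbb C$-algebra and $\delta$ the delta module at the origin. A $\mathcal D\otimes R$-module $\mathcal N$ supported at the origin is isomorphic to $\delta\otimes\overline{\mathcal N}$, where $\overline{\mathcal N}=\mathcal N/\sum_i\partial_i\mathcal N$. The functor $\mathcal N\mapsto\overline{\mathcal N}$ is exact on such modules.

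**Theorem 4.1.** *The codimension-one components of $V(B_F^a)$ are exactly the hyperplanes $s_X+j=0$ with $X$ dense, $a_X>0$ and $r_X\le j<r_X+a_X+\rho_X$.*

*Proof.* Put $M=S[1/g][s]\ell^s$ and $M_c=\mathcal D[s]\ell^{s+c}$. Let $\mathfrak p\subset\mathbb C[s]$ be a prime of height one. The module $M_0/M_a$ is cyclic with annihilator $B_F^a$. So $B_F^a\subseteq\mathfrak p$ if and only if $(M_0/M_a)_{\mathfrak p}\ne0$.

Let $\mathcal N$ be the localization at $\mathfrak p$ of $M_0/M_a$, of $M/M_0$, or of $M/M_a$. For an edge $X$, let $\mathcal N_X$ be the corresponding module for $\mathcal A_X$ on $V/X$, with the same coefficient ring. Where the remaining $\ell_i$ are invertible, $\mathcal N$ is the pullback of $\mathcal N_X$, twisted by their powers. The twist does not change the underlying $\mathcal O$-module. Hence the support of $\mathcal N$ is a union of edges.

Let $X$ be a maximal edge in this support. Then $\mathcal N_X$ is non-zero and supported at the origin, so $\overline{\mathcal N}_X\ne0$. For $q$ homogeneous of degree $k$, we have on $V/X$
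$$\sum_i\partial_i\big(x_i\,q\ell^s\big)=(s_X+r_X+k)\,q\ell^s.\tag{2}$$
So $s_X+r_X+k$ kills the degree $k$ part of $\overline{\mathcal N}_X$. It follows that $\mathfrak p=(s_X+r_X+k)$ for some $k\in\mathbb Z$. If $\mathcal A_X$ were decomposable, the Euler fields of two factors would put two independent linear forms into $\mathfrak p$. Thus $X$ is dense, and it is determined by $\mathfrak p$.

It remains to consider $\mathfrak p=(s_X+r_X+k)$ with $X$ dense. By the above, each of the three modules $\mathcal N_X$ is supported at the origin, and $\mathcal N=0$ if and only if $\mathcal N_X=0$.

Let $c\in\{0,a\}$ and $\mathcal N=(M/M_c)_{\mathfrak p}$. By (2), $\overline{\mathcal N}_X$ is a vector space over the residue field of $\mathfrak p$. After translating $s$ by $c$, it is a field extension of the generic fiber of the module $\mathbf Q_{k-c_X}$ of Proposition 2.3 for $\mathcal A_X$. Its dimension is therefore $\beta_X-h_X(k-c_X)$.

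By exactness, for $\mathcal N=(M_0/M_a)_{\mathfrak p}$ we obtain
$$\dim\overline{\mathcal N}_X=h_X(k)-h_X(k-a_X).$$
By Corollary 3.4, this is positive if and only if $a_X>0$ and $0\le k<a_X+\rho_X$. ∎

### 4.2. Roots below $-1$

**Theorem 4.2.** *Let $f=\ell^m$ and let $X$ be a dense edge. Then $b_f(-j/m_X)=0$ for $r_X\le j<r_X+m_X+\rho_X$. In particular, this holds for $r_X\le j\le m_X+d_X-r_X$.*

The second statement follows from the first and Corollary 3.4. The polynomial of $\mathcal A_X$ is a local Bernstein–Sato polynomial of $f$, so it divides $b_f$. We may therefore assume that $X=0$ and that $\mathcal A$ is essential and indecomposable. The case $n=1$ is elementary, so let $n\ge2$. Put
$$k=j-n\ge0,\qquad \sigma_0=-j/|m|.$$

*Proof for $j>|m|$.* Let $s=\sigma_0m\in\Pi_k$. We have $s_i+1<0$ for all $i$. Also $k>d-n$, because $j>|m|\ge d$. So $P(s)=H(s)$, by Proposition 2.4.

On the other hand, $s+m\in\Pi_{k-|m|}$ and $k-|m|<\rho$. Proposition 2.3 holds at every point, resonant or not. It gives $P(s+m)\ne H(s)$.

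Suppose that $b_f(\sigma_0)\ne0$. Specializing the functional equation gives $\ell^s\in\mathcal D\,\ell^{s+m}$. Hence
$$S\,\ell^s\subseteq S\,\ell^{s+m}+\sum_i\partial_i\big(S[1/g]\,\ell^s\big).$$
Taking homogeneous components gives $P(s)\subseteq P(s+m)$, a contradiction. ∎

### 4.3. Roots in $[-1,0)$

This range is known by [DY]. Deriving roots from the non-exactness of a form, by a vanishing theorem, is the method of Loeser [Loe]. Here the vanishing comes from the likelihood correspondence. We keep the assumptions of Section 4.2 and put $\mathcal L=\omega_Y(D)$.

**Lemma 4.3.** *We have $H^q(Y,\Omega_Y^p(\log(D+G))\otimes\mathcal L^{-1})=0$ for $p+q<N$.*

*Proof.* Write $\mathcal E^p=\Omega_Y^p(\log D)$, and let $(l)$ denote the twist by $lG$. By (W1), the kernel $\mathcal K$ of $W\otimes\mathcal O_Y\to\mathcal E^1$ is a vector bundle of rank $d-n$. Its determinant is $\mathcal L^{-1}$.

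The bundle $\pi\colon C\to Y$ of lines in $\mathcal K$ is the likelihood correspondence [Huh]. It has dimension $d-2$, and it dominates $\mathbb P(W)$ because $\beta>0$. So $\mathcal O_C(1)$ is nef and big. We have $\omega_C=\pi^*(\omega_Y\otimes\mathcal L)\otimes\mathcal O_C(n-d)$. For $b,l\ge0$, Serre duality gives
$$H^i\big(Y,\operatorname{Sym}^b\mathcal K\otimes\mathcal L^{-1}(-l)\big)^*=H^{N-i}\big(C,\ \omega_C\otimes\mathcal O_C(b+d-n)\otimes\pi^*\mathcal O_Y(lG)\big).$$
This vanishes for $i<N$, by the Kawamata–Viehweg theorem.

The sheaf $\mathcal E^p$ has a resolution with terms $\operatorname{Sym}^b\mathcal K\otimes\bigwedge^{p-b}W$, for $0\le b\le p$. Hence
$$H^q\big(\mathcal E^p\otimes\mathcal L^{-1}(-l)\big)=0\qquad\text{for }p+q<N,\ l\ge0.$$
It follows that the same holds for $\mathcal E^p|_G$ when $p+q<N-1$. By induction on $p$ and the sequence
$$0\to\Omega_G^{p-1}(\log D)(-1)\to\mathcal E^p|_G\to\Omega_G^p(\log D)\to0,$$
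it also holds for $\Omega_G^p(\log D)$ when $p+q<N-1$. The residue sequence
$$0\to\mathcal E^p\to\Omega_Y^p(\log(D+G))\to\Omega_G^{p-1}(\log D)\to0$$
finishes the proof. ∎

*Proof of Theorem 4.2 for $n\le j\le|m|$.* Since $k<|m|$, we can choose a divisor $q_0$ of $f$ of degree $k$. Take coordinates with $x_n=\xi$. Write $y=(x_1,\dots,x_N)$ and $\tilde q=q(y,1)$. The form $\eta=\tilde q_0\,dy$ vanishes nowhere on $U\setminus G$.

*Step 1: a lattice.* Let $M$ be the line bundle, given by a divisor supported on $D+G$, such that $\omega_Y(D+G)\otimes M=\mathcal O_Y(G)\cdot\eta$. Then $M\cong\mathcal L^{-1}$. Let $R=\mathbb C[\sigma]_{(\sigma-\sigma_0)}$ and put
$$\mathcal C=\big(\Omega_Y^\bullet(\log(D+G))\otimes M\otimes R,\ d+\sigma\operatorname{dlog}\tilde f\wedge{}\big),\qquad \Lambda=\mathbb H^N(Y,\mathcal C).$$
Let $\mathcal C_0$ be the fiber at $\sigma_0$. By Lemma 4.3, $\mathbb H^{N-1}(\mathcal C_0)=0$, and $H^0(\mathcal C_0^N)$ injects into $\mathbb H^N(\mathcal C_0)$. So $\Lambda$ is torsion-free, and
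$$[\eta]\notin(\sigma-\sigma_0)\Lambda.\tag{3}$$

The residue along $G$ is $-(|m|\sigma+n+k)$, which vanishes at $\sigma_0$. By Lemma 2.2, we may allow poles along $G$. Thus every polynomial multiple of $\eta$ defines a class in $\Lambda$. All residues are non-constant in $\sigma$. By Lemma 2.2 again, $\Lambda\otimes\mathbb C(\sigma)$ is the top cohomology of $U\setminus G$, twisted by $\tilde f^\sigma$.

*Step 2: a functional.* Write $(z)_e=\Gamma(z+e)/\Gamma(z)$. Define a $\mathbb C[\sigma]$-linear map $I\colon S[1/g][\sigma]f^\sigma\to\Lambda\otimes\mathbb C(\sigma)$ by
$$I(qf^\sigma)=(|m|\sigma+n)_e\,[\tilde q\,dy]\qquad\text{for $q$ homogeneous of degree }e.$$
Let $w=qf^\sigma$. Clearly $I(\partial_iw)=0$ for $i<n$. Euler's identity reads
$$x_n\partial_nw=(|m|\sigma+e)w-\sum_{i<n}x_i\partial_iw.$$
After integration by parts, the class of $\partial_nw$ on $\{x_n=1\}$ is $|m|\sigma+e+n-1$ times that of $w$. Hence $I(\partial_nw)=I(w)$.

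*Step 3: the functional equation.* Multiply the functional equation by $q_0$, move all derivatives to the left, and apply $I$. This gives
$$b_f(\sigma)\,(|m|\sigma+n)_k\,[\eta]=I(qf\cdot f^\sigma)\qquad\text{for some }q\in S[\sigma].$$
Each homogeneous component of $qf$ is a multiple of $q_0$ and has degree $e\ge|m|>k$. For such $e$, the factor $(|m|\sigma+n)_e$ vanishes at $\sigma_0$. So the right side lies in $(\sigma-\sigma_0)\Lambda$. The factor $(|m|\sigma+n)_k$ is a unit in $R$. By (3), $b_f(\sigma_0)=0$. ∎

### 4.4. Consequences

Saito [Sai, Theorem 1] proved that the roots of $b_g$ lie in $(-2+1/d,\,0)$ when $d\ge2$.

**Corollary 4.4.** *For $f=g$, the inclusions (1) hold. Moreover, $\rho_X\le d_X-r_X-1$ for each dense edge with $r_X\ge2$.*

*Proof.* The first inclusion is Theorem 4.2.

For the second, let $\sigma_0$ be a root. Choose a maximal edge $X$ such that $\sigma_0$ is a root of the polynomial $b_{g_X}$ of $\mathcal A_X$. If $g_X=g'g''$ in disjoint sets of variables, then $b_{g_X}$ divides $b_{g'}b_{g''}$. By maximality, $X$ is therefore dense.

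Also by maximality, the localization of $\mathcal D[\sigma]g_X^\sigma/\mathcal D[\sigma]g_X^{\sigma+1}$ at $\sigma_0$ is supported at the origin of $V/X$. Modulo derivatives, it is spanned by polynomial multiples of $g_X^\sigma$. Kashiwara's equivalence and (2) give $\sigma_0=-j/d_X$ with $j\ge r_X$. If $r_X=1$, then $j=1$. Otherwise, Saito's bound for $\mathcal A_X$ gives $j\le2d_X-2$.

The same bound applies to the root with $j=r_X+d_X+\rho_X-1$ from Theorem 4.2. This gives the estimate for $\rho_X$. ∎

Bath [Bat23, Theorems 1.1 and 1.4] proved that $B_F^a$ is principal and radical for tame $\mathcal A$ and every $a\ne0$.

**Corollary 4.5.** *Let $\mathcal A$ be tame. Then $B_F^a$ is generated by the product of the forms $s_X+j$, over all dense $X$ with $a_X>0$ and all $r_X\le j<r_X+a_X+\rho_X^{\rm ML}$. The roots of $b_{\ell^m}$ are exactly the numbers $-j/m_X$ with $X$ dense and $r_X\le j<r_X+m_X+\rho_X^{\rm ML}$.*

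*Proof.* Each $\mathcal A_X$ is tame, since projective dimension does not increase under localization. So $\rho_X=\rho_X^{\rm ML}$, by Corollary 3.4. The first claim follows from Theorem 4.1 and Bath's theorem.

Now take $a=m$ and substitute $s=\sigma m$ in the functional equation. This shows that $b_{\ell^m}$ divides $\prod(m_X\sigma+j)$, with the product taken over the same range. By Theorem 4.2, every root of this product is a root of $b_{\ell^m}$. ∎

## 5. Examples

We close with the two extreme values of $\rho$ and with a pair of arrangements that combinatorics cannot distinguish.

**Example 5.1.** Let $\mathcal A$ be free and indecomposable. Comparing Theorem 4.1 with Maisonobe's formula [Mai] gives $\rho=d-2n+1$. So the lower bound in Corollary 3.4 is sharp.

Let $\mathcal A$ be generic with $d>n$. Then $\beta=\binom{d-2}{n-1}=\dim S_{d-n-1}$, which forces $\rho\ge d-n-1$. By Corollary 4.4, equality holds. We recover Walther's roots $-j/d$ for $n\le j\le2d-2$ [Wal05].

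**Example 5.2.** Consider nine lines in $\mathbb P^2$ with six triple points and otherwise only double points. Ziegler found two such arrangements with the same intersection lattice. Walther [Wal17] showed that their Bernstein–Sato polynomials differ by the root $-16/9$.

Here $\beta=\binom72-6=15$. The arrangement is tame, so Corollaries 3.4 and 4.4 give $\rho^{\rm ML}\in\{4,5\}$. The space of plane quartics also has dimension $15$. Hence $\rho^{\rm ML}=5$ if and only if the critical points lie on a quartic.

By Corollary 4.5, the numbers $-j/9$ with $3\le j\le15$ are always roots. The only other possible root is $-16/9$. It occurs if and only if, for general data, the fifteen solutions of the likelihood equations lie on a quartic curve.
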